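\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\pr}{\operatorname{pr}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem*{example}{Example}
\newtheorem{definition}{Definition}
\numberwithin{definition}{section}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}

\title[Torelli for abstract homomorphisms]{A Torelli theorem for\\ abstract homomorphisms of Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D$ be a curve over $\bar{\F}_p$, and let $C$ be a curve of genus at least two over an arbitrary algebraically closed field. We show that a nonzero homomorphism of abstract groups between their Jacobians, which carries a positive proportion of the points of $D$ into $C$, is induced by a morphism of curves and an embedding of fields. For isomorphisms carrying one curve onto the other, this was conjectured by Bogomolov, Korotiaev and Tschinkel and proved by Zilber. We assume neither injectivity, nor compatibility with Galois actions, nor equality of the characteristics.

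We also prove, for subvarieties of abelian varieties of any dimension, that such a homomorphism is automatically compatible with Frobenius, modulo a stabilizer and up to isogeny.
\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a smooth projective curve of genus at least two over an algebraically closed field, embedded in its Jacobian $J_C$. Torelli's theorem recovers $C$ from the variety $J_C$ and its theta divisor. One can discard the algebraic structure, and keep only the abstract group of points of $J_C$ together with the subset formed by the points of $C$. This amounts to remembering the set of points of the curve and the relation of linear equivalence.

Bogomolov, Korotiaev and Tschinkel (\cite{BKT}) studied these data over $\bar{\F}_p$. They showed that the isogeny class of $J_C$ is determined, and conjectured that every isomorphism of such data comes from an isomorphism of curves and an automorphism of the field. Zilber (\cite{Z}) proved this over all algebraically closed fields, and Castle and Hasson (\cite{CH}) have extended it to subvarieties of abelian varieties. These proofs are model theoretic. They define the ground field inside the abstract structure, and transport it by the given isomorphism. Booher and Voloch (\cite{BV}) used Zilber's theorem to recover a curve from its unramified $L$-functions.

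A morphism of curves $D\to C$ also induces a homomorphism of Jacobians taking $D$ into $C$, and the corresponding problem is to show that there are no other homomorphisms with this property. Definable sets are not transported by a homomorphism, so the above methods do not apply. Creutz and Voloch (\cite{CV1}) raised the special case of this problem in which both curves are defined over the same finite field and the homomorphism is Galois equivariant. In that setting they showed that there is no nonzero homomorphism of this kind if $D$ has smaller genus than $C$, and later (\cite{CV2}) if $J_C$ is not an isogeny factor of $J_D$.

In this paper we solve the problem for arbitrary homomorphisms, when the source is defined over $\bar{\F}_p$. The target curve may be defined over any algebraically closed field, and there is no Galois hypothesis. Moreover, only a positive proportion of the points of $D$ is required to land on $C$. In this last respect the theorem goes beyond Zilber's over $\bar{\F}_p$ even for isomorphisms.

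The proof has two parts. The first produces the missing Galois action. A homomorphism and its first few composites with Frobenius intertwine Frobenius with an integer matrix, which acts on a power of the target. Counting points over all finite extensions of the ground field gives a measure invariant under this matrix. By recurrence we find a periodic subvariety, and a theorem of Pink and Roessler shows that the matrix acts on it as a Frobenius map. This part works in all dimensions.

In the second part, Tate's isogeny theorem represents the homomorphism over each finite field by an algebraic one. Its degree is too large for B\'ezout's theorem to be of use. But among boundedly many of its Frobenius conjugates, three are close to one another. B\'ezout's theorem does apply to their differences, and the differences determine a morphism of curves.

\subsubsection{Outline of the paper.}
Section \ref{sec:theorems} contains the statements, and examples showing the need for the hypotheses. In section \ref{sec:thick} we establish the facts about density and recurrence. Compatibility with Frobenius is proved in section \ref{sec:frob}. In section \ref{sec:descent} we descend the target curve to a finite field. The morphisms are constructed in section \ref{sec:approx}, one finite field at a time, and in section \ref{sec:proof} we pass to the limit.

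\section{Abstract homomorphisms and the main theorems}\label{sec:theorems}

Throughout, $k=\bar{\F}_p$, and $\Omega$ is an algebraically closed field of any characteristic. Curves are smooth, projective and connected, unless stated otherwise. A curve of positive genus is regarded as a subvariety of its Jacobian, by means of any translate of an Abel--Jacobi embedding. A morphism $g$ of curves induces a homomorphism $g_*$ of Jacobians.

For a variety $V$ over $k$ and an embedding $\gamma:k\to\Omega$, we write $\gamma V$ for the base change, and $\gamma:V(k)\to(\gamma V)(\Omega)$ for the map on points. When a model of $V$ over $\F_q$ has been chosen, $F$ denotes its $q$-power Frobenius endomorphism. The stabilizer of a subvariety of an abelian variety is always given its reduced structure.

If $A$ is an abelian variety over $k$, the group $A(k)$ is torsion and divisible. Thus a homomorphism on $A(k)$ which has finite image, or which is killed by a nonzero integer, is zero. Also, each element of $\Hom(A,A')\otimes\hat{\Z}$ defines a homomorphism $A(k)\to A'(k)$.

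\subsection{Thick sets}

\begin{definition}
Let $X$ be an irreducible variety of dimension $d\geq 1$ over $k$, with a model over $\F_q$. A subset $S\subset X(k)$ is {\em thick} if there is $\epsilon>0$ such that every positive integer divides some $n$ with
\begin{equation}\label{eq:thick}
|S\cap X(\F_{q^n})|\geq\epsilon q^{nd}.
\end{equation}
\end{definition}

This does not depend on the model, and $X(k)$ is thick by the Lang--Weil estimate (\cite{LW}). If $S$ is thick, there is an increasing sequence $n_1\mid n_2\mid\cdots$ with $j!\mid n_j$, along which (\ref{eq:thick}) holds. We call it an {\em adapted sequence}. Using such a sequence, we see that if a finite union of sets is thick, then so is one of the sets.

\subsection{A Torelli theorem for homomorphisms}

\begin{theorem}\label{main}
Let $D$ be a curve of positive genus over $k$, and let $C$ be a curve of genus at least two over $\Omega$. Let
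\[ \phi:J_D(k)\to J_C(\Omega) \]
be a nonzero homomorphism of abstract groups, such that the set $\{x\in D(k)\mid\phi(x)\in C(\Omega)\}$ is thick.

Then there are a field embedding $\gamma:k\to\Omega$, a curve $C_0$ over $k$ with an identification $\gamma C_0=C$, and a nonconstant separable morphism $g:D\to C_0$, such that
\[ \phi=\gamma\circ g_*. \]
Moreover $\phi(x)=\gamma(g(x))\in C(\Omega)$ for every $x\in D(k)$.
\end{theorem}

Say that a map $\theta:D(k)\to C(\Omega)$ {\em preserves linear equivalence} if $\sum x_i\sim\sum x'_i$ implies $\sum\theta(x_i)\sim\sum\theta(x'_i)$. Such a map induces a homomorphism of Jacobians. Taking $x_0$ and $\theta(x_0)$ as base points, we obtain the following.

\begin{corollary}
With $D$ and $C$ as above, every nonconstant map of sets $D(k)\to C(\Omega)$ which preserves linear equivalence is a separable morphism of curves followed by a field embedding.
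\end{corollary}

A separable morphism of curves which is injective on points is an isomorphism. This gives the following strengthening of Zilber's theorem over $k$.

\begin{corollary}
If the homomorphism $\phi$ of Theorem \ref{main} is injective, then it is induced by a field embedding $\gamma$ and an isomorphism $\gamma D\simeq C$.
\end{corollary}

\begin{example}
The field $k$ cannot be replaced by any algebraically closed field $K$ which is not algebraic over a finite field. Such a field has a nontrivial valuation. If $D$ is a curve over $K$ with good reduction $C$, then reduction of points preserves linear equivalence and has infinite fibres.
\end{example}

\begin{example}
It is not enough to assume (\ref{eq:thick}) for infinitely many $n$. Let $D=C$ be a curve of genus $a\geq 2$ over $\F_q$, and choose a prime $\ell$ not dividing $p\,|J_C(\F_q)|$. Let $\phi$ be the projection of $J_C(k)$ which kills the $\ell$-primary part. If $n$ is prime to $\ell\,|GL_{2a}(\F_\ell)|$, then $F^n$ and $F$ have the same fixed points on $J_C[\ell]$. So $\phi$ is the identity on $J_C(\F_{q^n})$ for all these $n$. But $\phi$ is not injective, and hence is not of the form given in Theorem \ref{main}.
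\end{example}

\subsection{Compatibility with Frobenius}

An irreducible closed subvariety $X$ of an abelian variety $A$ is said to {\em generate} $A$ if $X-X$ lies in no proper abelian subvariety.

\begin{theorem}\label{frob}
Let $A\neq 0$ be an abelian variety over $k$, generated by $X\subset A$. Let $B$ be an abelian variety over $\Omega$, and $Y\subset B$ a closed subset. Let $\phi:A(k)\to B(\Omega)$ be a homomorphism of abstract groups such that $X(k)\cap\phi^{-1}(Y)$ is thick.

Then there is an irreducible closed subset $Y'\subset Y$, with $X(k)\cap\phi^{-1}(Y')$ thick, for which one of the following holds. Here $G$ is the stabilizer of $Y'$, and $\bar\phi:A(k)\to(B/G)(\Omega)$ is induced by $\phi$.
\begin{enumerate}
\item $Y'$ is a coset of $G$, and $\bar\phi=0$.
\item $\Omega$ has characteristic $p$. Having fixed an embedding $k\subset\Omega$, there are an abelian variety $A'$ over $k$, an irreducible closed subvariety $X'\subset A'$, an algebraic homomorphism $\pi:A'_\Omega\to B/G$, an element $\psi\in\Hom(A,A')\otimes\hat{\Z}$ and an integer $e\geq 1$, such that
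\[ e\bar\phi=\pi\circ\psi \]
and $\pi(X'_\Omega)$ is a translate of $Y'/G$.
\end{enumerate}
\end{theorem}

The following consequence is an analogue, for homomorphisms and in all dimensions, of the isogeny theorem of \cite{BKT}.

\begin{corollary}
In Theorem \ref{frob}, suppose that $B$ is simple, $Y\neq B$ and $\phi\neq 0$. Then $\Omega$ has characteristic $p$, and $B$ is an isogeny factor of $A_\Omega$.
\end{corollary}

Indeed $G$ is finite, so that $e\bar\phi\neq 0$ for all $e\geq 1$. Thus case (2) holds, and $\Hom(A_\Omega,B/G)\neq 0$.

\section{Thick sets and recurrence}\label{sec:thick}

In this section we show that thick sets generate, and we prove a recurrence statement for the Zariski topology.

\subsection{Generation}

\begin{lemma}\label{gen}
Let $X\subset A$ be defined over $\F_q$, with $X$ of dimension $d\geq 1$ and generating $A$.
\begin{enumerate}
\item For each $\epsilon>0$ there is an integer $M$ with the following property. If $n$ is large and $S\subset X(\F_{q^n})$ has at least $\epsilon q^{nd}$ elements, then $S-S$ generates a subgroup of index at most $M$ in $A(\F_{q^n})$.
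\item If $S\subset X(k)$ is thick, then $S-S$ generates $A(k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a=\dim A$. The images of the maps
\[ s_r:X^{2r}\to A,\qquad (x_i,x'_i)_{i\leq r}\mapsto\sum_i(x_i-x'_i), \]
form an increasing sequence of irreducible closed sets. The sequence stabilizes at a closed subgroup, so $s_r$ is surjective for some $r$.

Over a dense open subset $A^0$, the fibres of $s_r$ have dimension $2rd-a$ and bounded degree. Each of them therefore has $O(q^{n(2rd-a)})$ points over $\F_{q^n}$. The complement of $s_r^{-1}(A^0)$ has $O(q^{n(2rd-1)})$ points. Since $|S^{2r}|\geq\epsilon^{2r}q^{2rnd}$, we get $|s_r(S^{2r})|\geq cq^{na}$ for large $n$, with $c>0$ independent of $n$ and $S$. As $|A(\F_{q^n})|=O(q^{na})$, this proves (1).

For (2), apply (1) along an adapted sequence. The subgroup generated by $S-S$ contains $M!\,A(\F_{q^{n_j}})$ for all large $j$. Hence it contains $M!\,A(k)=A(k)$.
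\end{proof}

\subsection{Recurrence}

The next lemma is a form of Poincar\'e recurrence for Noetherian spaces. Arguments of this kind are known from work on the dynamical Mordell--Lang problem (\cite{G, P}). We include a proof.

\begin{lemma}\label{rec}
Let $V$ be a variety over $\Omega$, and $\alpha:V\to V$ a finite morphism. Let $\nu$ be a finitely additive probability measure on all subsets of $V(\Omega)$, with $\nu(\alpha^{-1}T)=\nu(T)$ for all $T$. Then every closed set $T$ with $\nu(T)>0$ contains an irreducible closed set $Z$ such that $\nu(Z)>0$ and $\alpha^r(Z)=Z$ for some $r\geq 1$.
\end{lemma}

\begin{proof}
For $Z$ irreducible and closed, let $m(Z)$ be the infimum of $\nu(U)$ over the nonempty open subsets $U$ of $Z$. We claim that for every closed $T$,
\begin{equation}\label{eq:atoms}
\nu(T)=\sum_{Z\subset T}m(Z).
\end{equation}
Finitely many distinct irreducible closed sets have pairwise disjoint nonempty open subsets, and this gives the inequality $\geq$. For equality, use Noetherian induction. If $T$ is a union of two proper closed subsets, apply inclusion--exclusion to both sides. If $T$ is irreducible, choose a nonempty open $U\subset T$ with $\nu(U)$ arbitrarily close to $m(T)$, and apply the induction hypothesis to $T\setminus U$.

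By (\ref{eq:atoms}), there is $Z\subset T$ with $m(Z)>0$. We show that any such $Z$ is periodic. Suppose that $Z_1,\ldots,Z_t$ are distinct irreducible closed sets with the same image $Z'$. The preimage of a nonempty open subset of $Z'$ contains disjoint nonempty open subsets of the $Z_i$. Hence
\begin{equation}\label{eq:mass}
m(Z')\geq m(Z_1)+\cdots+m(Z_t).
\end{equation}
In particular, $m(\alpha^iZ)$ is nondecreasing in $i$. Since the total mass is $1$, the orbit of $Z$ is finite. It ends in a cycle, on which $m$ is constant. If $Z$ were not on this cycle, some member of the cycle would be the image both of its predecessor on the cycle and of another set of positive mass. This contradicts (\ref{eq:mass}).
\end{proof}

\section{Compatibility with Frobenius: Proof of Theorem \ref{frob}}\label{sec:frob}

We use two known theorems. The first is the case of abelian varieties of \cite[Theorem 3.1]{PR}.

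\begin{theorem}[Pink--Roessler]\label{pr}
Let $V$ be an abelian variety over $\Omega$, let $\beta:V\to V$ be an isogeny, and let $Z\subset V$ be an irreducible closed subvariety with $\beta(Z)=Z$. Let $H$ be the stabilizer of $Z$, and $\bar\beta$ the induced isogeny of $V/H$.

Then there are finitely many abelian varieties $V_i$, isogenies $\beta_i:V_i\to V_i$, homomorphisms $h_i:V_i\to V/H$ and irreducible closed subvarieties $Z_i\subset V_i$, such that:
\begin{itemize}
\item $\bar\beta\circ h_i=h_i\circ\beta_i$, and $\beta_i(Z_i)$ is a translate of $Z_i$;
\item $h=\sum h_i:\prod V_i\to V/H$ has finite kernel, and $Z/H$ is a translate of $h(\prod Z_i)$;
\item some positive power of $\beta_i$ is either the identity, or the Frobenius endomorphism of a model of $V_i$ over a finite subfield of $\Omega$.
\end{itemize}
\end{theorem}

The second is Tate's isogeny theorem, in the following form.

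\begin{theorem}[Tate]\label{tate}
Let $A$ and $A'$ be abelian varieties over $\F_q$. Every homomorphism $A(k)\to A'(k)$ commuting with $F$ is induced by an element of $\Hom_{\F_q}(A,A')\otimes\hat{\Z}$. In particular, it agrees on any given finite subgroup with an element of $\Hom_{\F_q}(A,A')$.
\end{theorem}

On the $\ell$-primary parts with $\ell\neq p$, this is the main theorem of \cite{T}. On the $p$-primary parts we are given a homomorphism between the \'etale quotients of the $p$-divisible groups. The connected--\'etale sequences split over $\F_q$, so it extends to a homomorphism $A[p^\infty]\to A'[p^\infty]$. This comes from $\Hom_{\F_q}(A,A')\otimes\Z_p$, by the $p$-adic form of Tate's theorem (\cite{WM}).

\subsection{The companion matrix}

Keep the notation of Theorem \ref{frob}, and choose models of $A$ and $X$ over $\F_q$. Let
\[ P(T)=T^m+c_{m-1}T^{m-1}+\cdots+c_0\in\Z[T] \]
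be the characteristic polynomial of $F$ on $A$. Its complex roots have absolute value $q^{1/2}$. Put $V=B^m$, and let $\pr:V\to B$ be the first projection. Define
\begin{align*}
\Phi(a)&=\big(\phi(a),\phi(Fa),\ldots,\phi(F^{m-1}a)\big),\qquad a\in A(k),\\
\alpha(b_0,\ldots,b_{m-1})&=\Big(b_1,\ldots,b_{m-1},-\sum_i c_ib_i\Big).
\end{align*}
Since $c_0\neq 0$, the map $\alpha$ is an isogeny of $V$. Since $P(F)=0$ and $\phi$ is additive,
\begin{equation}\label{eq:inter}
\Phi\circ F=\alpha\circ\Phi.
\end{equation}
Companion matrices are used in a similar way, for a Galois automorphism of the target, in the proof of the Manin--Mumford conjecture in \cite{PR}, following Hrushovski (\cite{H}). Here the relation comes from the source, and no automorphism of $\Omega$ is involved.

\subsection{A periodic subvariety}

Let $(n_j)$ be a sequence adapted to $S=X(k)\cap\phi^{-1}(Y)$. Fix a nonprincipal ultrafilter on the indices $j$. For $T\subset X(k)$, let
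\[ \mu(T)=\lim_j\frac{|T\cap X(\F_{q^{n_j}})|}{|X(\F_{q^{n_j}})|}, \]
the limit being taken along the ultrafilter. This is a finitely additive probability measure. It is invariant under $F$, which permutes each $X(\F_{q^n})$. By the Lang--Weil estimate, $\mu(S)>0$, and every set of positive measure is thick.

Let $\nu$ be the image of $\mu$ under $\Phi$. It is invariant under $\alpha$ by (\ref{eq:inter}), and $\nu(\pr^{-1}Y)=\mu(S)>0$. Lemma \ref{rec} gives an irreducible closed set $Z\subset\pr^{-1}(Y)$ and $r\geq 1$, such that $\alpha^r(Z)=Z$ and
\[ S_Z=X(k)\cap\Phi^{-1}(Z) \]
is thick. Put $Y'=\pr(Z)$. Then $X(k)\cap\phi^{-1}(Y')$ contains $S_Z$, and so is thick.

Apply Theorem \ref{pr} to $Z$ and $\beta=\alpha^r$, omitting any $V_i$ which is zero. We have $\pr(H)\subset G$, so $\pr$ induces a homomorphism $\overline{\pr}:V/H\to B/G$. Let $\bar\Phi:A(k)\to(V/H)(\Omega)$ be induced by $\Phi$, and let $V'$ be the image of $h$. The set $\bar\Phi(S_Z)$ lies in a translate of $V'$. By Part (2) of Lemma \ref{gen},
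\begin{equation}\label{eq:image}
\bar\Phi(A(k))\subset V'(\Omega).
\end{equation}

If $V'=0$, then $Z$ is a coset of $H$ and $\bar\Phi=0$. Hence $Y'$ is a coset of $G$, and $\bar\phi=\overline{\pr}\circ\bar\Phi=0$. This is case (1). From now on we assume that $V'\neq 0$.

\subsection{Comparison of weights}

Let $P_r\in\Z[T]$ be the monic polynomial whose roots are the $r$-th powers of the roots of $P$. Then $P_r(\beta)=0$, by the Cayley--Hamilton theorem. As $h_i$ has finite kernel, $P_r(\beta_i)=0$. So the roots of the characteristic polynomial of $\beta_i^s$ have absolute value $q^{rs/2}$, for each $s\geq 1$.

It follows that no positive power of $\beta_i$ is the identity. If $\beta_i^s$ is the Frobenius endomorphism of a model over a field with $Q$ elements, then $Q=q^{rs}$ by Weil's theorem. In particular, $\Omega$ has characteristic $p$. Fix an embedding $k\subset\Omega$.

Choose one $s$ which works for all $i$, and put $N=rs$. Then $\prod V_i=A'_\Omega$, for an abelian variety $A'$ over $\F_{q^N}$ whose Frobenius endomorphism $F'$ satisfies
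\[ \bar\beta^s\circ h=h\circ F'. \]
The variety $F'(\prod Z_i)$ is a translate of $\prod Z_i$. Since $F'-1$ is surjective, some translate of $\prod Z_i$ is stable under $F'$. On $A'(\Omega)$, the map $F'$ coincides with the action of the automorphism $t\mapsto t^{q^N}$ of $\Omega$. So this translate is $X'_\Omega$, for a subvariety $X'$ defined over $\F_{q^N}$.

Choose an isogeny $h':V'\to A'_\Omega$ such that $hh'$ and $h'h$ are multiplication by an integer $e\geq 1$. Then $h'\circ\bar\beta^s=F'\circ h'$ on $V'$. By (\ref{eq:image}), we may define
\[ \psi=h'\circ\bar\Phi,\qquad \pi=\overline{\pr}\circ h. \]
The values of $\psi$ are torsion points, and so lie in $A'(k)$. By (\ref{eq:inter}), we have $\psi\circ F^N=F'\circ\psi$. Theorem \ref{tate} shows that $\psi$ comes from $\Hom(A,A')\otimes\hat{\Z}$. Finally $\pi\circ\psi=e\bar\phi$, and $\pi(X'_\Omega)$ is a translate of $\overline{\pr}(Z/H)=Y'/G$. This is case (2), and Theorem \ref{frob} is proved. \qed

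\section{Descent to a finite field}\label{sec:descent}

We now turn to curves. In this section we show that the data of Theorem \ref{main} are defined over a finite field.

\subsection{The difference map}

Let $C$ be a curve of genus at least two over an algebraically closed field. Define
\[ \delta:C^3\to J_C^2,\qquad\delta(y_1,y_2,y_3)=(y_2-y_1,\,y_3-y_1). \]

\begin{lemma}\label{diff}
If $y_1,y_2,y_3$ are distinct, the fibre of $\delta$ through $(y_1,y_2,y_3)$ has no other point. In particular, the stabilizer of $C$ in $J_C$ is trivial.
\end{lemma}

\begin{proof}
Suppose that $(y'_1,y'_2,y'_3)$ has the same image. It suffices to show that $y'_1=y_1$. For $i=2,3$, we have $y_i+y'_1\sim y'_i+y_1$. If $y'_1\neq y_1$, these two divisors are different, since only the second contains $y_1$. So $C$ is hyperelliptic, and $y'_1$ is the conjugate of $y_i$ under the hyperelliptic involution. As this holds for $i=2$ and $i=3$, we get $y_2=y_3$, a contradiction.

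If $C+b=C$, apply the first assertion with $y'_i=y_i+b$.
\end{proof}

\subsection{Curves dominated by constant curves}

We recall the theorem of de Franchis and Severi, which is valid in all characteristics (\cite{S, K}). The function field of a curve $\Gamma$ over $k$ has only finitely many subfields which contain $k$, have genus at least two, and over which it is separable. In particular, there are only finitely many nonconstant separable morphisms from $\Gamma$ to a given curve of genus at least two. The following consequence is well known.

\begin{lemma}\label{const}
Let $k\subset\Omega$, let $\Gamma$ be a curve over $k$, and let $f:\Gamma_\Omega\to C$ be a nonconstant morphism to a curve of genus at least two. Then $C$ is the base change of a curve over $k$.
\end{lemma}

\begin{proof}
Replacing $\Gamma$ by a Frobenius twist, we may assume that $f$ is separable. Spread $f$ out over an integral $k$-variety $T$, to a finite flat morphism $\Gamma\times T\to\mathcal C$ of smooth families of curves, separable on each fibre. The subschemes
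\[ R_t=\Gamma\times_{\mathcal C_t}\Gamma\subset\Gamma\times\Gamma \]
form a flat family over $T$. For $t\in T(k)$, the subscheme $R_t$ depends only on the subfield $k(\mathcal C_t)$ of $k(\Gamma)$. So the map from $T$ to the Hilbert scheme takes finitely many values, and is constant. For any $t\in T(k)$, the curves $C$ and $(\mathcal C_t)_\Omega$ are then quotients of $\Gamma_\Omega$ by the same finite flat equivalence relation, and hence are isomorphic.
\end{proof}

\begin{proposition}\label{descent}
Under the hypotheses of Theorem \ref{main}, the field $\Omega$ has characteristic $p$. Fix an embedding $k\subset\Omega$. Then for some $q$, the pairs $D\subset J_D$ and $C\subset J_C$ have models over $\F_q$, such that $\phi$ takes values in $J_C(k)$ and commutes with $F$.
\end{proposition}

\begin{proof}
By Part (2) of Lemma \ref{gen}, the nonzero homomorphism $\phi$ is not constant on any thick subset of $D(k)$. Hence the image of a thick set is infinite.

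Apply Theorem \ref{frob} with $X=D$ and $Y=C$. By the preceding remark, $Y'=C$. Lemma \ref{diff} gives $G=0$, so we are in case (2). Thus $\Omega$ has characteristic $p$, we have $e\phi=\pi\circ\psi$, and $\pi(X'_\Omega)$ is a translate of $C$.

Choose two points of $X'(k)$ with different images under $\pi$, and join them by an irreducible, possibly singular, curve in $X'$. Lemma \ref{const}, applied to its normalization, shows that $C$ is defined over $k$. Hence so is $J_C$. The torsion points of $J_C(\Omega)$ lie in $J_C(k)$, so $\phi$ takes values in $J_C(k)$. The subvariety $C\subset J_C$ then contains infinitely many $k$-points, and is itself defined over $k$.

A homomorphism between abelian varieties over $k$, defined over $\Omega$, is already defined over $k$. This applies to $\pi$, and so $e\phi$ comes from $\Hom(J_D,J_C)\otimes\hat{\Z}$. Choose $q$ so that both pairs, and all elements of the finitely generated group $\Hom(J_D,J_C)$, are defined over $\F_q$. Then $e(\phi F-F\phi)=0$, whence $\phi F=F\phi$.
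\end{proof}

\section{Approximation by morphisms}\label{sec:approx}

We work in the situation provided by Proposition \ref{descent}. Write $A=J_D$ and $B=J_C$, and let
\[ S_n=\{x\in D(\F_{q^n})\mid\phi(x)\in C(k)\}. \]
Fix $\epsilon>0$ and an adapted sequence $(n_j)$ with $|S_{n_j}|\geq\epsilon q^{n_j}$. Since $\phi$ has infinite image,
\begin{equation}\label{eq:grow}
|\phi(A(\F_{q^{n_j}}))|\to\infty\quad\mbox{as}\quad j\to\infty.
\end{equation}
The aim of this section is the following proposition.

\begin{proposition}\label{approx}
For every sufficiently large $n$ in the adapted sequence, there are a nonconstant morphism $g_n:D\to C$, an integer $t_n\geq 0$, and a subset $S'_n\subset S_n$ with at least $\epsilon q^n/2$ elements, such that
\[ g_n(x)=F^{t_n}\phi(x)\qquad\mbox{for all } x\in S'_n. \]
\end{proposition}

Covering a ball in a Mordell--Weil lattice by small sets, in order to control points on a curve, is an idea going back to Mumford (\cite{M}). We apply it to representatives of the Frobenius conjugates of $\phi$.

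\subsection{Degrees}

Let $\Lambda=\Hom_{\F_q}(A,B)$, and fix a symmetric ample line bundle $L$ on $B$, defined over $\F_q$. For $f\in\Lambda$, put
\[ \|f\|^2=\deg(f^*L|_D). \]
By the theorem of the cube, this is an integer valued quadratic form. It is positive for $f\neq 0$, since $D$ generates $A$. So $\|\cdot\|$ extends to a Euclidean norm on $\Lambda\otimes\R$. From $F^*L\simeq L^q$, we get
\[ \|fF\|=\|Ff\|=q^{1/2}\|f\|. \]

\begin{lemma}\label{small}
There is a constant $c$ such that for all $n\geq 1$ and $i\geq 0$, some $f_{n,i}\in\Lambda$ agrees with $F^i\phi$ on $A(\F_{q^n})$ and satisfies $\|f_{n,i}\|\leq cq^{n/2}$.
\end{lemma}

\begin{proof}
By Theorem \ref{tate}, some $f\in\Lambda$ agrees with $F^i\phi$ on $A(\F_{q^n})$. Let $(e_l)$ be a basis of $\Lambda$. As $F^n-1$ is an isogeny, the elements $e_l(F^n-1)$ form a basis of $\Lambda\otimes\R$. They vanish on $A(\F_{q^n})$, and
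\[ \|e_l(F^n-1)\|\leq 2q^{n/2}\|e_l\|. \]
Subtract from $f$ an integral combination of them, so that its coordinates in this basis lie in $[0,1)$. The lemma follows, with $c=2\sum_l\|e_l\|$.
\end{proof}

\begin{lemma}\label{bezout}
Let $W\subset B^2$ be a closed subset. There is a constant $c_W$ such that for all $u,v\in\Lambda$ with $(u,v)(D)\not\subset W$,
\[ |\{x\in D(k)\mid(u(x),v(x))\in W\}|\leq c_W(\|u\|^2+\|v\|^2). \]
\end{lemma}

\begin{proof}
Choose $c_W$ so that $W$ is the common zero set of some sections of $(L\boxtimes L)^{c_W}$. One of these has nonzero pullback to $D$. The right hand side is the degree of the pulled back bundle.
\end{proof}

\subsection{Proof of Proposition \ref{approx}}

Consider the closed subsets of $B^2$
\[ W=\delta(C^3),\qquad W_0=\{(b,b')\mid b=0,\ b'=0\ \mbox{or}\ b=b'\}. \]
Choose $\eta>0$ with
\[ 2\eta^2\max(c_W,c_{W_0})\leq\epsilon/2. \]
Cover the closed ball of radius $c$ in $\Lambda\otimes\R$ by finitely many sets of diameter at most $\eta$, and let $I$ be their number. Note that $I$ does not depend on $n$.

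Let $n$ be a large member of the adapted sequence. Among the vectors $q^{-n/2}f_{n,i}$ with $0\leq i\leq 2I$, three lie in the same set of the cover. Let their indices be $i_1<i_2<i_3$, and put
\[ u=f_{n,i_2}-f_{n,i_1},\qquad v=f_{n,i_3}-f_{n,i_1}. \]
Then
\begin{equation}\label{eq:uv}
\|u\|^2+\|v\|^2\leq 2\eta^2q^n.
\end{equation}

For $x\in S_n$, all the points $F^i\phi(x)$ lie on $C$, as $C$ is defined over $\F_q$. Hence
\begin{equation}\label{eq:delta}
(u(x),v(x))=\delta\big(F^{i_1}\phi(x),F^{i_2}\phi(x),F^{i_3}\phi(x)\big)\in W.
\end{equation}
There are at least $\epsilon q^n$ such points $x$. By Lemma \ref{bezout}, (\ref{eq:uv}) and the choice of $\eta$, we conclude that
\[ (u,v)(D)\subset W. \]

We claim that $(u,v)(D)\not\subset W_0$. Otherwise one of $u$, $v$ and $u-v$ vanishes on $D$, and so is zero. Then $(F^i-1)\phi$ vanishes on $A(\F_{q^n})$, for some $1\leq i\leq 2I$. This means that $\phi(A(\F_{q^n}))\subset B(\F_{q^i})$, which contradicts (\ref{eq:grow}) for large $n$.

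Thus $D^0=\{x\in D\mid(u,v)(x)\notin W_0\}$ is a dense open subset of $D$. Put $S'_n=S_n\cap D^0(k)$. By Lemma \ref{bezout} and (\ref{eq:uv}) again, $|S'_n|\geq\epsilon q^n/2$.

The preimage of $W\setminus W_0$ under $\delta$ is the set of triples of distinct points. By Lemma \ref{diff}, the proper morphism
\[ D^0\times_{B^2}C^3\to D^0 \]
is bijective on geometric points. For $x\in D^0(k)$, let $y_1(x)$ be the first member of the unique triple above $x$. The fibre product is defined over $\F_q$, so $y_1(Fx)=Fy_1(x)$.

Let $\Gamma$ be the smooth projective model of the reduced fibre product. The map $\Gamma\to D$ is purely inseparable. So for some $t\geq 0$, the endomorphism $F^t$ of $D$ factors as $D\to\Gamma\to D$. Let $g_n$ be the composite of $D\to\Gamma$ with the map $\Gamma\to C$ given by the first member of the triple. Then
\[ g_n(x)=y_1(F^tx)=F^ty_1(x),\qquad x\in D^0(k). \]
By (\ref{eq:delta}), we have $y_1(x)=F^{i_1}\phi(x)$ for $x\in S'_n$. This gives the required identity, with $t_n=t+i_1$.

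If $g_n$ were constant, then $\phi$ would be constant on $S'_n$. Part (1) of Lemma \ref{gen} would bound $|\phi(A(\F_{q^n}))|$ independently of $n$, contrary to (\ref{eq:grow}). So $g_n$ is nonconstant for large $n$. \qed

\section{Proof of Theorem \ref{main}}\label{sec:proof}

By Proposition \ref{descent}, we may assume that $\Omega=k$, and that we are in the situation of section \ref{sec:approx}. Let $\sigma$ be the automorphism $t\mapsto t^p$ of $k$, and write $q=p^f$. The twist $\sigma^aC$ depends only on $a$ modulo $f$.

Each morphism $g_n$ of Proposition \ref{approx} is the composite of a separable morphism $g'_n:D\to\sigma^{-a_n}C$ with the Frobenius morphism $\sigma^{-a_n}C\to C$, for some $a_n\geq 0$. On points, the latter is the map $\sigma^{a_n}$. With $b_n=a_n-ft_n$, we obtain
\[ \phi(x)=\sigma^{b_n}(g'_n(x)),\qquad x\in S'_n. \]

There are finitely many twists of $C$. By the theorem of de Franchis, there are finitely many nonconstant separable morphisms from $D$ to each of them. Pass to a subsequence along which the class of $a_n$ modulo $f$ and the morphism $g'_n$ are constant, and denote this morphism by $g:D\to C_0$. The group $\operatorname{Gal}(k/\F_p)\simeq\hat{\Z}$ is compact and metrizable. Passing to a further subsequence, we may assume that $\sigma^{b_n}$ converges to an automorphism $\gamma$ of $k$. Then $\gamma C_0=C$.

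The homomorphisms $\phi$ and $\sigma^{b_n}\circ g_*$ agree on $S'_n-S'_n$. By Part (1) of Lemma \ref{gen}, there is an integer $M$, independent of $n$, such that
\[ M!\,(\phi-\sigma^{b_n}\circ g_*)=0\quad\mbox{on } A(\F_{q^n}). \]
Let $z\in A(k)$. For all large $n$ in the subsequence, we have $z\in A(\F_{q^n})$ and $\sigma^{b_n}(g_*z)=\gamma(g_*z)$. Hence $M!\,(\phi-\gamma\circ g_*)=0$ on $A(k)$. As $A(k)$ is divisible,
\[ \phi=\gamma\circ g_*. \]

It follows that $b=\phi(x)-\gamma(g(x))\in B(k)$ does not depend on $x\in D(k)$. So $\phi(D(k))\subset C+b$. The set $\phi(D(k))$ also contains infinitely many points of $C$, being the image of a set containing a thick subset mapped into $C$. Therefore $C+b=C$, and $b=0$ by Lemma \ref{diff}. This proves the last assertion of Theorem \ref{main}. \qed

\end{document}
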